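# A Constant-Loss Expander Hierarchy and its Application to Dynamic All-Pairs Maximum Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an unweighted $n$-vertex graph undergoing edge insertions and deletions can be represented by a forest of *static* graphs that preserves every cut up to a constant factor. For every fixed $\epsilon>0$, the representation is maintained deterministically in $O(n^\epsilon)$ worst-case update time. This gives:

1. The first fully dynamic **constant-approximate** all-pairs maximum flow oracle with sublinear update time and query time. The update time is $O(n^\epsilon)$ and the query time is $O(1)$. Previous oracles with sublinear update and query time lose at least a logarithmic factor.
2. An $f(n)$-approximate oracle with $n^{o(1)}$ update time, for arbitrarily slowly growing $f$. In this regime the best known approximation was $n^{o(1)}$.
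3. A tree flow sparsifier of polylogarithmic quality with $n^{o(1)}$ update time. The best known quality in this regime was also $n^{o(1)}$.

The main tool is a close-to-linear time expander decomposition whose boundary-linkedness is a constant, rather than $1/\mathrm{polylog}(n)$.

## 1 Introduction

In static graphs, the all-pairs maximum flow problem has an essentially optimal solution. A Gomory–Hu tree [GH61] stores all the values, answers a query in constant time, and can be built in almost-linear time [AKL+25]. Much less is known when the graph changes.

Goranci, Räcke, Saranurak and Tan [GRST21] gave the first fully dynamic oracle with $n^{o(1)}$ update and query time. Their *expander hierarchy* repeatedly partitions the graph into boundary-linked expanders and contracts them. Its approximation factor is $n^{o(1)}$, and the authors suggested that it could be a building block for far more accurate algorithms. The factor has since been reduced to $\mathrm{polylog}(n)$, at the price of $n^\epsilon$ update time [GHK+26].

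Two obstacles stand in the way of a constant factor. First, each contraction loses the boundary-linkedness of its clusters. Efficient decompositions make this loss at least logarithmic, since they repeatedly approximate sparsest cuts. Second, the hierarchy is a tree that approximates all cuts, and any such tree loses $\Omega(\log n)$ on a grid [BL99, RS14]. In this paper we remove both obstacles.

### 1.1 Our Results: The Constant-Loss Hierarchy

Fix $\phi>0$ such that $1/\phi$ is an integer. For vertex sets $S\subseteq U$ of a graph $G=(V,E)$, define
$$\mathrm{cut}_U(S)=|E(S,U\setminus S)|,\qquad \mu_U(S)=|E(S,V\setminus U)|+\phi\,\mathrm{vol}(S),\qquad \mu(U)=\mu_U(U),$$
where $\mathrm{vol}(S)$ is the sum of the degrees in $G$. We call $U$ **$\gamma$-linked** if
$$\min\{\mu_U(S),\mu_U(U\setminus S)\}\le\gamma\cdot\mathrm{cut}_U(S)\quad\text{for all }S\subseteq U.$$
In the terminology of [GRST21], such a set is $(1/\gamma,\phi/\gamma)$-boundary-linked. Our first theorem makes $\gamma$ independent of the size of the graph.

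**Theorem 1.1.** *Let $G$ be a multigraph of volume at most $N$, let $\beta\in(0,1/2]$, and let $1/\phi\le N$. There is a deterministic algorithm that partitions any set $R$ of non-isolated vertices into $\gamma_0$-linked clusters such that*
$$\gamma_0=2^{\mathrm{poly}(1/\beta)}\qquad\text{and}\qquad\sum_C\mu(C)\le 4N^\beta\mu(R).$$
*Its running time is $\mathrm{vol}(R)\cdot\phi^{-2}N^{3\beta+o(1)}2^{\mathrm{poly}(1/\beta)}$.*

To get past the lower bound for trees, we keep the inside of each cluster. A **block forest** of depth $L$ is a capacitated graph formed from subgraphs called *blocks*. Each block has a level in $\{0,\dots,L-1\}$ and a distinguished vertex, its *hub*. Blocks are vertex-disjoint, except that the hub of a level-$i$ block may be a non-hub vertex of one level-$(i+1)$ block.

We write $a\approx_\Gamma b$ if $a/\Gamma\le b\le\Gamma a$. Throughout, $c>0$ is a sufficiently small absolute constant, and the $o(1)$ terms do not depend on $\epsilon$.

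**Theorem 1.2.** *Let $G=(V,E)$ be a simple $n$-vertex graph undergoing edge insertions and deletions, and let $\log^{-c}n\le\epsilon\le1$. There is a deterministic algorithm with $n^{\epsilon+o(1)}$ worst-case update time that, after each update, points to a block forest $F$ of depth $O(1/\epsilon)$ with $V\subseteq V(F)$ such that*
$$\mathrm{mincut}_F(S_1,S_2)\approx_\Gamma\mathrm{mincut}_G(S_1,S_2)\quad\text{for all disjoint }S_1,S_2\subseteq V,$$
*where $\Gamma=2^{\mathrm{poly}(1/\epsilon)}$. Initialization on an $m$-edge graph takes $(n+m)n^{\epsilon+o(1)}$ time. A block is never modified after its creation, and the same bounds hold if an almost-linear time static algorithm is run on every block when it is created.*

### 1.2 Applications

**All-pairs maximum flow.** We store a Gomory–Hu tree for every block.

**Theorem 1.3.** *For $\log^{-c}n\le\epsilon\le1$, there is a deterministic fully dynamic algorithm on unweighted graphs with $n^{\epsilon+o(1)}$ worst-case update time. Given any $s,t$, it returns a $2^{\mathrm{poly}(1/\epsilon)}$-approximation of the $s$-$t$ maximum flow value in $O(1/\epsilon)$ time.*

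A fixed $\epsilon$ gives a constant approximation. Letting $\epsilon$ tend to zero slowly gives $n^{o(1)}$ update time with approximation $O(\log^* n)$, or any other easily computed function tending to infinity. The answers come from an approximate Gomory–Hu tree of the current graph (Section 8).

| Reference | Approximation | Update time |
|---|---|---|
| [KK25] | exact | $n^{3/2+o(1)}$ |
| sparsify and recompute, see [GKP+26] | $1.01$ | $\tilde O(n)$ |
| [CGH+20] | $\log n\,(\log\log n)^{O(1)}$ | $\tilde O(n^{2/3})$ |
| [GHK+26] | $\mathrm{polylog}(n)$ | $O(n^\epsilon)$ |
| [GRST21, BCK+24] | $n^{o(1)}$ | $n^{o(1)}$ |
| **This paper** | $O(1)$ | $O(n^\epsilon)$ |
| **This paper** | any $\omega(1)$ | $n^{o(1)}$ |

*Table 1: Fully dynamic all-pairs maximum flow. Several of the earlier results also allow capacities.*

Better accuracy with fast updates is known in restricted settings: connectivity at most $(\log n)^{o(1)}$ [JS21], planar graphs [FGM+26], and dense partially dynamic graphs [GKP+26].

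**Tree flow sparsifiers.** Storing a Räcke tree for every block improves the quality in [GRST21] from $n^{o(1)}$ to polylogarithmic. The same improvement follows for their multi-commodity flow, multi-cut and multi-way cut queries.

**Corollary 1.4.** *There is a randomized fully dynamic algorithm on unweighted graphs with $n^{o(1)}$ worst-case update time. Given $k$ terminals, it returns a tree flow sparsifier of quality $\mathrm{polylog}(n)$ for them in $O(k\log^2n)$ time. It is correct with high probability against an adaptive adversary.*

**Limitations.** Like those of [GRST21], our results are for unweighted graphs. The constant in Theorem 1.3 grows as $\epsilon$ decreases. We obtain neither an approximation arbitrarily close to $1$ nor polylogarithmic update time.

### 1.3 Comparison of Techniques

Chuzhoy [Chu12] showed that a set with $z$ boundary edges splits into $1/3$-well-linked clusters with $O(z^3)$ boundary edges in total. Her algorithm finds sparsest cuts exactly and takes time exponential in $z$. We also trade a polynomial blow-up for constant linkedness. To do so efficiently, we use multiway cuts that need not be sparse.

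The embedding step uses multiplicative weights with a dynamic distance oracle, following [Mad10, CKPS23]. We use the oracle of Haeupler, Long and Saranurak [HLS24], whose main theorem is the analogue of Theorem 1.3 for distances. Charging a cut against the size of the pieces it creates is in the spirit of Seymour [Sey95]. The treatment of unrouted demands follows [CGL+20, SW19].

The dynamic part uses the contraction hierarchy of [GRST21], the pruning of [SW19], and the batch framework of [NSW17, JS21]. The additional point is that pruning preserves *every cut* of a block up to a constant factor, and not only its expansion.

## 2 Technical Overview

### 2.1 Constant Linkedness

Let $U$ have $k$ boundary edges. We try to embed an expander on these edges into $G[U]$ with a large constant congestion. If this mostly succeeds, one minimum cut extracts a linked cluster. Otherwise we obtain edge lengths of total at most a small constant times $k$, under which the boundary does not fit in a unit ball.

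The usual next step is to find a sparse cut, which loses $\log k$. Instead we cut all of $U$ into pieces and track the potential $\mu(U)\,\mathrm{vol}(U)^\beta$. Cutting into pieces that are $x$ times smaller costs about $\log x$ times the total length, but these new boundary edges are discounted by $x^{-\beta}$. If large pieces are removed first, every cut edge receives this discount at both endpoints. The discounted costs form a convergent series, so a constant congestion is enough to make the potential drop.

### 2.2 Robustness Against Updates

For each cluster $C$ we form a block by joining every $v\in C$ to a hub with capacity $\mu_C(v)$. The hubs are the vertices of the next level. Each level loses a constant factor, and for $\phi=n^{-\Theta(\epsilon)}$ there are only $O(1/\epsilon)$ levels.

A batch of updates is handled by pruning the affected clusters and decomposing the pruned vertices again. The flow that certifies the pruning shows that the *old* block still approximates all cuts among the surviving vertices. So only new clusters need new blocks. Each batch costs a further constant factor, and $O(1/\epsilon)$ batches suffice for worst-case bounds.

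## 3 Preliminaries

Graphs may have parallel edges. Logarithms are to base $2$, and $\tilde O$ hides $\mathrm{polylog}(N)$ factors. We write $\mathrm{out}_G(S)=|E(S,V\setminus S)|$, and $\mathrm{Ball}(v,r)$ for the set of vertices within distance $r$ of $v$. We use the following known results.

**Lemma 3.1 (Distance oracle [HLS24, Theorem 1.1, with path reporting]).** *There are an integer $\sigma=2^{\mathrm{poly}(1/\beta)}$ and a deterministic data structure for graphs of size $O(M)$, $M\le N$, with positive integer lengths bounded by $O(M)$. It is initialized in $MN^\beta2^{\mathrm{poly}(1/\beta)}$ time, and changes a length in $N^\beta 2^{\mathrm{poly}(1/\beta)}$ time. Given $(u,v,\theta)$, it either certifies $\mathrm{dist}(u,v)>\theta$ or returns a $u$-$v$ walk of length at most $\sigma\theta$. A query takes $\tilde O(2^{\mathrm{poly}(1/\beta)})$ time plus time linear in the number of edges of the walk.*

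To get this form, take $\sigma$ to be the square of the approximation factor in [HLS24], and subdivide edges to remove parallel ones. Their theorem requires $\beta\ge\log^{-\Omega(1)}M$. If this fails, then $M\le2^{\mathrm{poly}(1/\beta)}$ and Dijkstra's algorithm suffices.

**Lemma 3.2 (Local flow [SW19]; [GRST21, Lemma 3.2]).** *Let $H$ be a graph, possibly with self-loops, given by adjacency lists. Let $\lambda\ge1$ be an integer, and let $\Delta\ge 0$ be vertex weights with total $\|\Delta\|\le\mathrm{vol}(H)/3$. In $\tilde O(\lambda\|\Delta\|)$ time one can deterministically find a set $P$ with $\mathrm{vol}_H(P)\le2\|\Delta\|$ and $\mathrm{out}_H(P)\le2\|\Delta\|/\lambda$ such that every $S\subseteq V(H)\setminus P$ satisfies*
$$\Delta(S)+\lambda|E_H(S,P)|\le\mathrm{vol}_H(S)+\lambda|E_H(S,V(H)\setminus(P\cup S))|.$$

The inequality is the cut condition for the feasible flow in the cited lemma, with all edge capacities equal to $\lambda$.

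**Lemma 3.3 (Explicit expanders, see [CGL+20]).** *There is a constant $c_0\in(0,1]$ such that, for every $t\ge2$, one can construct in $O(t)$ time a $t$-vertex graph $X$ of maximum degree $9$ with $\mathrm{out}_X(Y)\ge c_0\min\{|Y|,t-|Y|\}$ for all $Y$.*

**Lemma 3.4 (Region growing [LR99, GVY96]).** *Consider a graph with positive edge lengths of total at most $\Lambda$, a vertex $v$, and numbers $r,s>0$. Some ball around $v$ of radius in $[r/2,r]$ has at most*
$$\frac2r\ln\Big(1+\frac\Lambda s\Big)\cdot\big(s+\text{total length of the edges incident to the ball}\big)$$
*outgoing edges. It can be found in time near-linear in the number of incident edges.*

Finally, minimum $s$-$t$ cuts [BCK+23] and Gomory–Hu trees [AKL+25] can be computed deterministically in $m^{1+o(1)}$ time for polynomially bounded integer capacities. For minimum cuts, the dependence on larger capacities is polylogarithmic.

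## 4 Expander Decomposition with Constant Linkedness

In this section we prove Theorem 1.1. Fix a nonempty set $U\subseteq R$ and write $M=\mathrm{vol}(U)$ and $k=\mu(U)$, so that $\phi M\le k\le2M$. Volumes always refer to degrees in $G$.

### 4.1 A Size-Sensitive Partition

**Lemma 4.1.** *There is an integer $Q=2^{O(1/\beta^3)}$ such that the following holds. Given positive lengths on $G[U]$ with total $\Lambda$, we can partition $U$ in $\tilde O(MN^{3\beta}/\beta)$ time into pieces, each contained in a ball of radius $1$, such that*
$$\sum_{uv\text{ between pieces}}\Big(\frac{\max\{\mathrm{vol}(U_u),\mathrm{vol}(U_v)\}}{M}\Big)^{\beta}\le Q\Lambda .$$
*Here $U_u$ is the piece containing $u$.*

*Proof.* If $G[U]$ has no edges, return singletons. Otherwise let $a=\lceil1/\beta\rceil$.

*A test for heavy balls.* Given $r$ and $x$, the following procedure works in any induced subgraph of $G[U]$. It either finds $v$ with $\mathrm{vol}(\mathrm{Ball}(v,4^ar))>M/x$, or certifies that all balls of radius $r$ have volume at most $M/x$. It is a variant of the cover construction of [ABCP98].

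While there is an unmarked vertex $v$, find the least $i\ge 0$ with
$$\mathrm{vol}(\mathrm{Ball}(v,4^{i+1}r))\le N^\beta\,\mathrm{vol}(\mathrm{Ball}(v,4^ir)).$$
We have $i<a$, because all these volumes lie in $[1,N]$. If the larger ball has volume more than $M/x$, return $v$. Otherwise mark $\mathrm{Ball}(v,3\cdot4^ir)$. The ball of radius $r$ around any newly marked vertex lies inside $\mathrm{Ball}(v,4^{i+1}r)$, so the certificate is correct.

Centers with the same $i$ are more than $3\cdot4^ir$ apart, so their balls of radius $4^ir$ are disjoint. Hence the test takes $\tilde O(aN^\beta M)$ time.

*The partition.* Put $\kappa=2\cdot4^a$, $r_j=\kappa^{-j}$ and $x_j=2^{2^j-1}$. Let $J$ be the least index with $x_J\ge N^\beta$. Since $x_{j+1}=2x_j^2$, we have $x_J\le2N^{2\beta}$. We remove pieces in phases $0,\dots,J$, maintaining this invariant:

> From the start of phase $j$ on, every ball of radius $r_j$ in the remaining graph has volume at most $M/x_j$.

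This holds trivially for $j=0$. In phase $j<J$, run the test with parameters $(r_{j+1},x_{j+1})$. If it returns $v$, remove the ball given by Lemma 3.4 with $r=r_j$ and $s=\Lambda/x_{j+1}$, and repeat. Otherwise the invariant holds for $j+1$, and the phase ends. Since $4^ar_{j+1}=r_j/2$, each removed ball has volume more than $M/x_{j+1}$. So the phase removes fewer than $x_{j+1}$ balls.

In phase $J$, remove balls around arbitrary vertices, with $r=r_J$ and $s=\Lambda/M$, until no vertex is left. There are at most $M$ such balls. Over all phases we run $O(x_J)$ tests, which gives the running time.

*The cost.* In each phase the values $s$ sum to at most $\Lambda$, and each edge is incident to at most one ball at the time that ball is removed. Also $\ln(1+x_{j+1})\le2^{j+1}$ and $\ln(1+M)\le2^{J+1}/\beta$. So phase $j$ cuts at most $8(2\kappa)^j\Lambda/\beta$ edges.

Both endpoints of such an edge lie in pieces removed in phase $j$ or later. By the invariant, these pieces have volume at most $M/x_j$. Using $\log(2\kappa)\le6/\beta$ and $2^j-1\ge j^2/2$, the sum in the lemma is at most
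$$\frac{8\Lambda}\beta\sum_{j\ge0}2^{6j/\beta-\beta j^2/2}\le\frac{8\Lambda}\beta\sum_{j\ge0}2^{25/\beta^3-j}=2^{O(1/\beta^3)}\Lambda.\qquad\square$$

### 4.2 The Key Subroutine

We use an auxiliary measure that gives comparable weight to $\mu_U$ and to the volume. Let $q=\lceil k/(\phi M)\rceil$ and define
$$\nu(S)=\mu_U(S)+\phi q\,\mathrm{vol}(S).$$
Then $k/M\le\phi q\le2k/M$ and $2k\le\nu(U)\le3k$. Set
$$\zeta=c_0/100,\qquad Z=\lceil800Q/(\zeta\beta)\rceil,\qquad D=28\sigma Z .$$
Note that $Z$ and $D$ are $2^{\mathrm{poly}(1/\beta)}$.

**Lemma 4.2 (Embed or spread).** *In $\tilde O(M\phi^{-2}N^\beta2^{\mathrm{poly}(1/\beta)})$ time we can compute one of the following.*

1. *Vertex weights $y\ge0$ with $y(U)\le6\zeta k$ such that, for all $S\subseteq U$,*
$$c_0\min\{\nu(S),\nu(U\setminus S)\}\le D\,\mathrm{cut}_U(S)+y(S).$$
2. *Positive lengths on $G[U]$ with total at most $10k/Z$ such that $\nu(U\setminus\mathrm{Ball}(v,1))\ge\zeta k/5$ for every $v\in U$.*

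*Proof.* Place $\nu(v)/\phi$ tokens on each $v\in U$; this number is an integer. Let $X$ be the expander of Lemma 3.3 on the $t=\nu(U)/\phi$ tokens. We regard its edges as demands. There are at most $9t/2\le14k/\phi$ of them.

Let $\theta=ZM/k$ and $\tau=14\sigma Z/\phi$. Each edge $e$ of $G[U]$ has a load, initially $0$, and a weight $w(e)=2^{\mathrm{load}(e)/\tau}$. Let $W=\sum_ew(e)$. We make $T=\lceil\log N\rceil$ passes over the demands.

Let $W_0$ be the value of $W$ at the start of a pass. During the pass, $\ell(e)$ is the least power of two that is at least $\max\{1,Mw(e)/W_0\}$. We keep these lengths in a fresh oracle from Lemma 3.1. For each demand we query the oracle with threshold $\theta$. If it returns a walk, we shorten the walk to a simple path and increment the loads along it. Otherwise we *skip* the demand.

The edges of one path have total weight at most $(W_0/M)\sigma\theta=W_0\sigma Z/k$. Since $2^{1/\tau}-1\le1/\tau$, one pass increases $W$ by at most
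$$\frac{14k}{\phi}\cdot\frac{W_0\sigma Z}{k\tau}=W_0 .$$
So $W\le2W_0$ throughout the pass, and
$$\sum_e\ell(e)\le\sum_e\big(1+2Mw(e)/W_0\big)\le5M.$$
Thus each length changes $O(\log M)$ times per pass. Each walk has at most $\sigma\theta\le\sigma Z/\phi$ edges. This proves the running time.

*Case 1: every pass skips at most $\zeta t$ demands.* At the end $W\le2^TM\le2^{2T}$, so every load is at most $2T\tau$. Let each path carry $\phi/T$ units of flow. Then each edge carries at most $2\phi\tau=D$ units.

Each time a demand is skipped, add $\phi/T$ to $y$ at both of its endpoints. Then $y(U)\le2\zeta\phi t\le6\zeta k$.

Now fix $S\subseteq U$. At least $(c_0/\phi)\min\{\nu(S),\nu(U\setminus S)\}$ demands cross from $S$ to $U\setminus S$. In every pass, each of them is either routed across the cut or contributes to $y(S)$. This gives the first outcome.

*Case 2: some pass skips more than $\zeta t$ demands.* Stop at the end of that pass. Lengths only increase during a pass, so the endpoints of each skipped demand are still more than $\theta$ apart. Hence any ball of radius $\theta/2$ misses a token of every skipped demand. As $X$ has maximum degree $9$, the ball misses $\nu$-measure at least $\zeta\nu(U)/9\ge\zeta k/5$. Dividing all lengths by $\theta/2$ gives the second outcome. $\square$

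### 4.3 The Algorithm

Starting from $U=R$, apply Lemma 4.2.

- **Outcome 1.** Use one minimum $s$-$t$ cut computation to find a set $P\subseteq U$ minimizing
$$\Psi(P)=D\,\mathrm{cut}_U(P)+\tfrac{c_0}2\nu(P)-y(P).$$
Output the cluster $C=U\setminus P$, and recurse on $P$ if it is nonempty.
- **Outcome 2.** Apply Lemma 4.1 to the lengths, and recurse on every piece.

### 4.4 The Analysis

Define the potential $\Phi(U)=\mu(U)\,\mathrm{vol}(U)^\beta$, and let $\gamma_0=\lceil4D/c_0\rceil+3$.

**Claim 4.3.** *In Outcome 1, the cluster $C$ is $\gamma_0$-linked, $\mu(C)\le2k$, and $\Phi(P)\le\Phi(U)/2$.*

*Proof.* Since $\Psi(P)\le\Psi(\emptyset)=0$, we have
$$D\,\mathrm{cut}_U(P)+\tfrac{c_0}2\nu(P)\le6\zeta k.$$
So $\nu(P)\le0.12k$ and $\mathrm{cut}_U(P)\le0.06k$. Hence $\mu(P)\le\nu(P)+\mathrm{cut}_U(P)\le k/2$ and $\mu(C)\le k+\mathrm{cut}_U(P)\le2k$. This proves the last two statements.

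Take $S\subseteq C$ with $\nu(S)\le\nu(C\setminus S)$. Put $x=\mathrm{cut}_C(S)$ and $p=|E(S,P)|$. From $\Psi(P\cup S)\ge\Psi(P)$ we get
$$Dp+y(S)\le Dx+\tfrac{c_0}2\nu(S).\tag{1}$$
By Lemma 4.2 and (1),
$$c_0\nu(S)\le D(x+p)+y(S)\le2Dx+\tfrac{c_0}2\nu(S).$$
So $\nu(S)\le4Dx/c_0$, and then (1) gives $p\le3x$. Therefore $\mu_C(S)\le\nu(S)+p\le\gamma_0x$. $\square$

**Claim 4.4.** *In Outcome 2, the pieces $U_1,U_2,\dots$ satisfy $\sum_j\Phi(U_j)\le(1-\zeta\beta/40)\Phi(U)$.*

*Proof.* Put $z_j=(\mathrm{vol}(U_j)/M)^\beta\le1$. Since $\mu(U_j)=\mu_U(U_j)+\mathrm{cut}_U(U_j)$,
$$\frac{1}{M^\beta}\sum_j\Phi(U_j)=\sum_j\mu_U(U_j)z_j+\sum_j\mathrm{cut}_U(U_j)z_j .$$
By Lemma 4.1, the second sum is at most $2Q\cdot10k/Z\le\zeta\beta k/40$. It remains to bound the first sum by $(1-\zeta\beta/20)k$.

Let $U_1$ be a piece of largest volume. It lies in a unit ball, so $\nu(U\setminus U_1)\ge\zeta k/5$. One of the two terms of $\nu$ accounts for half of this.

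- Suppose $\mu_U(U\setminus U_1)\ge\zeta k/10$. Every piece other than $U_1$ has volume at most $M/2$, so $z_j\le2^{-\beta}\le1-\beta/2$ for $j>1$. The bound follows.
- Otherwise $\phi q\,\mathrm{vol}(U\setminus U_1)\ge\zeta k/10$, so $\mathrm{vol}(U\setminus U_1)\ge\zeta M/20$. Then every $z_j$ is at most $(1-\zeta/20)^\beta\le1-\zeta\beta/20$, and the bound follows again. $\square$

*Proof of Theorem 1.1.* All output clusters are $\gamma_0$-linked by Claim 4.3. We show by induction that the clusters produced from $U$ have total measure at most $4\Phi(U)$. In Outcome 1, the total is at most $2k+4\Phi(P)\le4\Phi(U)$. In Outcome 2, the bound follows from Claim 4.4. Finally, $\Phi(R)\le N^\beta\mu(R)$.

The potential of a nonempty set lies between $\phi\ge1/N$ and $2N^2$. It shrinks by a factor $1-\Omega(\beta)$ in each recursive call, so the recursion has depth $O(\beta^{-1}\log N)$. Sets at the same depth are disjoint. The running time now follows from Lemmas 4.1 and 4.2 and the cost of the minimum cuts. $\square$

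## 5 Block Forest From Expander Hierarchy

For a cluster $C$ and $S\subseteq C$, define
$$f_C(S)=\mathrm{cut}_C(S)+\mu_C(S).$$
The **fresh block** of $C$ consists of $G[C]$ with unit capacities, a hub $h_C$, and an edge $vh_C$ of capacity $\mu_C(v)$ for each $v\in C$. In this block, the cut around $S$ has capacity exactly $f_C(S)$.

A capacitated graph $B$ containing $C\cup\{h_C\}$ **$\gamma$-represents** $C$ if
$$\mathrm{mincut}_B\big(S,(C\setminus S)\cup\{h_C\}\big)\approx_\gamma f_C(S)\quad\text{for all }S\subseteq C.$$
In particular, the fresh block $1$-represents $C$.

**Definition 5.1.** A *$\gamma$-hierarchy* of $G$ is a sequence of multigraphs $G_0=G,G_1,\dots,G_L$, where $G_L$ has no edges, such that the following hold for every $i<L$.

1. The non-isolated vertices of $G_i$ are partitioned into $\gamma$-linked clusters.
2. $G_{i+1}$ has a vertex $h_C$ for each cluster $C$, and an edge $h_Ch_{C'}$ for each edge of $G_i$ between distinct clusters $C$ and $C'$.
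3. Each cluster $C$ has a block $B_C$ that $\gamma$-represents it. The vertices of $B_C$ outside $C\cup\{h_C\}$ belong to no other block.

The union of the blocks, together with the isolated vertices of $G$, is a block forest $F$ of depth $L$.

**Lemma 5.2.** *For all disjoint $S_1,S_2\subseteq V$, we have $\mathrm{mincut}_F(S_1,S_2)\approx_\Gamma\mathrm{mincut}_G(S_1,S_2)$ with $\Gamma=(3\gamma)^{L+1}$.*

*Proof.* Let $F_i$ consist of $V(G_i)$ and all blocks of level at least $i$. For $S\subseteq V(G_i)$, let $g_i(S)=\mathrm{mincut}_{F_i}(S,V(G_i)\setminus S)$. We show by downward induction that $g_i(S)$ is within a factor $(3\gamma)^{L-i+1}$ of $\mathrm{out}_{G_i}(S)$. The lemma then follows by taking $i=0$ and minimizing over the sets $S$ that separate $S_1$ from $S_2$. For $i=L$, both quantities are zero.

Fix $i<L$ and $S\subseteq V(G_i)$. For a set of hubs $Y\subseteq V(G_{i+1})$, let $S_C^Y$ be the set of vertices of $C$ that disagree with their hub. That is, $S_C^Y=C\cap S$ if $h_C\notin Y$, and $S_C^Y=C\setminus S$ otherwise. Define
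$$A(Y)=\mathrm{out}_{G_{i+1}}(Y)+\sum_Cf_C(S_C^Y).$$
Once the sides of the hubs are fixed, the level-$i$ blocks and $F_{i+1}$ can be cut independently. By induction and Property 3, $g_i(S)$ is therefore within a factor $(3\gamma)^{L-i}$ of $\min_YA(Y)$. It suffices to prove
$$\mathrm{out}_{G_i}(S)\le\min_YA(Y)\le3\gamma\,\mathrm{out}_{G_i}(S).$$

For the first inequality, fix $Y$ and an edge cut by $S$. If the edge lies inside a cluster $C$, it is counted by $\mathrm{cut}_C(S_C^Y)$. If it joins two clusters, then either $Y$ separates their hubs or one endpoint disagrees with its hub. In the latter case the edge is counted by some $\mu_C(S_C^Y)$.

For the second inequality, choose $Y$ so that each $S_C^Y$ is the side of smaller $\mu_C$-measure. Then $\mu_C(S_C^Y)\le\gamma\,\mathrm{cut}_C(S\cap C)$. An edge cut by $Y$ is either an inter-cluster edge cut by $S$ or has a disagreeing endpoint. Hence $A(Y)$ is at most the number of inter-cluster edges cut by $S$ plus $(1+2\gamma)\sum_C\mathrm{cut}_C(S\cap C)$. $\square$

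## 6 Pruning That Preserves All Cuts

Suppose a batch of edge updates turns $G$ into $G'$. Let $u(v)$ be the number of updates incident to $v$.

**Lemma 6.1.** *Let $\gamma\ge1$ be an integer. Suppose $C$ is $\gamma$-linked in $G$, has no isolated vertex of $G$, and is $\gamma$-represented by $B$. In $\tilde O(\gamma^2u(C)/\phi^2)$ time we can find $P\subseteq C$ such that $C'=C\setminus P$ satisfies:*

1. *$\mu_C(P)+\mathrm{cut}_C(P)\le48\gamma\,u(C)$, measured in $G$.*
2. *$C'$ is $9\gamma$-linked in $G'$.*
3. *The same graph $B$, with the same hub, $9\gamma$-represents $C'$ in $G'$.*
4. *$C'$ contains no isolated vertex of $G'$.*

*Proof.* If $\mu(C)<48\gamma u(C)$, take $P=C$. Otherwise let $H$ be $G[C]$ with self-loops added so that $\deg_H(v)=\mu_C(v)/\phi$. Its adjacency lists can be simulated from those of $G$. Apply Lemma 3.2 with $\lambda=2\gamma/\phi$ and $\Delta(v)=8\lambda u(v)$. The condition $\|\Delta\|\le\mathrm{vol}(H)/3$ holds. We obtain $\mu_C(P)\le32\gamma u(C)$ and $\mathrm{cut}_C(P)\le16u(C)$, which proves Property 1.

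Fix $S\subseteq C'$. In $G$, put
$$x=|E(S,C'\setminus S)|,\qquad p=|E(S,P)|,\qquad \mu=\mu_C(S),\qquad u=u(S).$$
In $G'$, put $x'=\mathrm{cut}_{C'}(S)$ and $\mu'=\mu_{C'}(S)$. Each update changes a cut, a boundary count or a degree by at most one, so
$$|x'-x|\le u,\qquad|\mu'-(\mu+p)|\le2u.\tag2$$
Dividing the inequality of Lemma 3.2 by $\lambda$ gives
$$8u+p\le x+\frac{\mu}{2\gamma}.\tag3$$

*Property 2.* By symmetry, assume $\mu_C(S)\le\mu_C(C'\setminus S)$. Since $C$ is $\gamma$-linked, $\mu\le\gamma(x+p)$. Substituting this into (3) gives $16u+p\le3x$. Hence $\mu\le4\gamma x$. By (2), $x'\ge13x/16$ and
$$\mu'\le\mu+p+2u\le7\gamma x\le9\gamma x'.$$

*Properties 3 and 4.* Now let $S\subseteq C'$ be arbitrary. By (3), $8u+p\le x+\mu$. Together with (2), this gives
$$\tfrac58(x+\mu)\le x'+\mu'\le2(x+\mu).\tag4$$
For $S=\{v\}$ we have $\mu>0$, so $x'+\mu'>0$. This proves Property 4.

Let $f^*$ be the minimum of $f_C(S'')$ in $G$ over all $S''\subseteq C$ with $S''\cap C'=S$. Every such set has $f_C(S'')\ge x+\mu$, and $S''=S$ has value $x+p+\mu$. So
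$$x+\mu\le f^*\le2(x+\mu).$$
By (4), $f^*$ is within a factor $16/5$ of $x'+\mu'$, which is $f_{C'}(S)$ in $G'$. Finally, minimizing the guarantee of $B$ over the same sets $S''$ shows that $\mathrm{mincut}_B(S,(C'\setminus S)\cup\{h_C\})\approx_\gamma f^*$. This proves Property 3. $\square$

## 7 The Fully Dynamic Hierarchy

We fix the parameters
$$N=n^2,\quad\eta=\epsilon/16,\quad\beta=\eta^2,\quad\phi=1/\lceil N^\eta\rceil,\quad b=\lceil1/\eta\rceil,\quad L=\lfloor2/\eta\rfloor+1,$$
$$\gamma=9^b\gamma_0,\qquad K=4N^\beta,\qquad\rho=200\gamma K,\qquad N_i=N\phi^{i/2}.$$
For $c$ small enough, all factors $2^{\mathrm{poly}(1/\epsilon)}$ that arise are $N^{o(1)}$. We may assume that $n$ exceeds an absolute constant, and then
$$K+2b\rho\le\phi^{-1/2}.\tag5$$
Note also that $N_L<1$.

### 7.1 A Bounded Number of Batches

**Lemma 7.1.** *A $\gamma$-hierarchy can be built deterministically in $(n+m)N^{3\eta+o(1)}$ time and maintained through $b$ batches of updates. A batch of $k$ updates takes $kN^{7\eta+o(1)}$ time. Blocks are created and discarded, but never modified.*

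*Proof.* To *build from level $i$*, apply Theorem 1.1 to the non-isolated vertices of $G_i$, give each cluster its fresh block, form $G_{i+1}$, and continue up to level $L$. We initialize by building from level $0$.

A batch is processed from the bottom up. Suppose that level $i$ receives $k_i>0$ updates. If $k_i>\phi N_i$, we apply them and build from level $i$. Otherwise we do the following.

1. Apply Lemma 6.1 to every cluster touched by an update. The surviving part keeps its hub and its block. The pruned vertices remain in that block as private copies. If nothing survives, discard the block.
2. Apply the updates to $G_i$. Let $R$ consist of the pruned vertices and the previously isolated vertices touched by an update, omitting those that are now isolated.
3. Apply Theorem 1.1 to $R$. Give each new cluster a new hub and its fresh block.
4. Send the resulting edge changes of $G_{i+1}$ to level $i+1$ as one batch.

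The hub of a discarded block becomes isolated in $G_{i+1}$. By Property 4 of Lemma 6.1, it then belongs to no cluster, and we remove it from $G_{i+1}$.

*Correctness.* The measure $\mu_C$ depends only on $C$ and its incident edges, so untouched clusters are unaffected. By Lemma 6.1, after $j\le b$ batches every cluster is $9^j\gamma_0$-linked and $9^j\gamma_0$-represented.

*Recourse.* We have $\sum_vu(v)=2k_i$. So in the updated graph, Property 1 of Lemma 6.1 gives
$$\mu(R)\le(48\gamma+2)\cdot2k_i\le100\gamma k_i .$$
There are three kinds of changes to $G_{i+1}$:

- at most $k_i$ caused directly by the updates;
- at most $96\gamma k_i$ deletions of old inter-cluster edges incident to pruned vertices;
- at most $K\mu(R)$ insertions of inter-cluster edges incident to $R$.

Thus $k_{i+1}\le\rho k_i$.

*Depth.* We claim that $\mathrm{vol}(G_i)\le N_i$ always holds. This is clear for $i=0$. When level $i$ is built, Theorem 1.1 gives $\mathrm{vol}(G_{i+1})\le K\phi N_i$. Until level $i$ is built again, it processes at most $b$ batches, and each adds at most $\rho\phi N_i$ edges to $G_{i+1}$. By (5),
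$$\mathrm{vol}(G_{i+1})\le(K+2b\rho)\phi N_i\le N_{i+1}.$$
In particular, $G_L$ has no edges.

*Running time.* Theorem 1.1 spends $\phi^{-2}N^{3\beta+o(1)}$ time per unit of volume, which gives the initialization bound. In Step 3, $\mathrm{vol}(R)\le100\gamma k_i/\phi$. If we build from level $i$, the total volume involved is at most $LN_i\le Lk_i/\phi$. In both cases the time is $k_i\phi^{-3}N^{3\beta+o(1)}$, which also covers the pruning. Since $k_i\le\rho^Lk\le kN^{3\eta+o(1)}$, the bound follows. $\square$

The fresh block of $C$ has $O(\mathrm{vol}(C))$ edges. After scaling by $1/\phi$, its capacities are integers of size $O(\mathrm{vol}(C)/\phi)$. Padding the block to size at least $1/\phi$ makes them polynomially bounded. An almost-linear time algorithm then costs $\phi^{-1}N^{o(1)}$ per unit of volume, so it can be run on every new block within the bounds of Lemma 7.1.

### 7.2 Deamortization

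We use the standard reduction from batches to worst-case updates.

**Lemma 7.2 ([NSW17], formalized in [JS21]).** *Suppose a data structure can be built in time $t_{\rm pre}$ and then processes $b$ batches of at most $w\ge2\cdot6^b$ updates each, a batch of size $k$ taking time $kt_{\rm upd}$. Then there is a fully dynamic algorithm with worst-case update time*
$$2^{O(b)}\big(t_{\rm pre}/w+w^{1/b}t_{\rm upd}\big).$$
*It keeps $2^{O(b)}$ instances of the data structure, initially built on the input graph. After each update it points to an instance that represents the current graph and has processed at most $b$ batches. The reduction is deterministic.*

*Proof of Theorem 1.2.* Apply Lemma 7.2 to Lemma 7.1, with $w=N$ and $t_{\rm pre}=N^{1+3\eta+o(1)}$. The update time is $N^{8\eta+o(1)}=n^{\epsilon+o(1)}$. By Lemma 5.2, the block forest of the designated instance preserves cuts within a factor $(3\gamma)^{L+1}=2^{\mathrm{poly}(1/\epsilon)}$. $\square$

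## 8 Applications

### 8.1 All-Pairs Maximum Flow and Gomory–Hu Trees

*Proof of Theorem 1.3.* When a block is created, compute its Gomory–Hu tree. Preprocess this tree in near-linear time for constant-time path-minimum queries, using a Cartesian tree and lowest common ancestors. We can then read off the minimum cut value between any two vertices of the block in $O(1)$ time.

Given $s\ne t$, set $s_0=s$ and $t_0=t$. For $i=0,1,\dots$ do the following.

- If $s_i$ or $t_i$ has no cluster, return $0$.
- If both lie in the same cluster $C$, record $\mathrm{mincut}_{B_C}(s_i,t_i)$ and return the smallest recorded value.
- Otherwise let $s_{i+1}$ and $t_{i+1}$ be the hubs of their clusters. Record the minimum cut value between $s_i$ and $s_{i+1}$ in their block, and likewise for $t_i$ and $t_{i+1}$.

Blocks meet only in cut vertices of $F$. So the returned value is exactly $\mathrm{mincut}_F(s,t)$, which is within a factor $\Gamma$ of $\mathrm{mincut}_G(s,t)$. The query takes $O(L)=O(1/\epsilon)$ time. $\square$

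The union of the trees of the blocks is a forest on a superset of $V$, and it also describes the cuts. Delete the lightest edge on its $s$-$t$ path. This splits one block along a minimum cut and leaves every other block uncut. By Theorem 1.2, the vertices of $V$ on the side of $s$ form an $s$-$t$ cut of $G$ with at most $\Gamma^2\,\mathrm{mincut}_G(s,t)$ edges. Thus the forest is a $\Gamma^2$-approximate Gomory–Hu tree with Steiner vertices.

### 8.2 Tree Flow Sparsifiers

*Proof of Corollary 1.4.* Choose $\epsilon=(\log\log n)^{-c'}$, with $c'>0$ small enough that $\Gamma\le\log n$. The update time is then $n^{o(1)}$.

For each new block, run the near-linear time algorithm of [RST14, Pen16]. With high probability, it returns a tree of height $O(\log n)$ whose leaves are the vertices of the block and which preserves all cuts of the block within a factor $\mathrm{polylog}(n)$. Each run uses fresh randomness after its block is fixed, so an adaptive adversary does not affect the guarantee.

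Glue these trees at the hubs to obtain a forest $\mathcal T$. Both $\mathrm{mincut}_F$ and $\mathrm{mincut}_{\mathcal T}$ are minima, over the sides of the shared vertices, of sums with one term per block. Hence the loss of the static trees is paid only once. After scaling the capacities,
$$\mathrm{out}_G(S)\le\mathrm{mincut}_{\mathcal T}(S,V\setminus S)\le\mathrm{polylog}(n)\cdot\mathrm{out}_G(S)\quad\text{for all }S\subseteq V.$$

By the left inequality, a demand that is routable in $G$ respects the capacity of every edge of $\mathcal T$, so it is routable in $\mathcal T$. By the right inequality, a demand that is routable in $\mathcal T$ satisfies all cut conditions of $G$ up to a factor $\mathrm{polylog}(n)$. The $O(\log n)$ flow-cut gap [LLR95, AR98] then routes it in $G$ with polylogarithmic congestion.

Root each component of $\mathcal T$ at its highest hub. A query returns the union of the paths from the terminals to their roots. Each path has $O(L\log n)=O(\log^2n)$ edges. $\square$
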